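\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\anc}{\operatorname{anc}}
\newcommand{\Settle}{\textsc{Settle}}
\newcommand{\Extend}{\textsc{Extend}}
\newcommand{\Close}{\textsc{Close}}
\newcommand{\Descend}{\textsc{Descend}}
\newcommand{\Merge}{\textsc{Merge}}
\newcommand{\Pull}{\textsc{Pull}}

\begin{document}

\title{Hierarchical SCC Decomposition\\ of Edge-Weighted Graphs in $o(m\log n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the edges of a directed graph are inserted in the order of their weights, its strongly connected components (SCCs) merge and form a hierarchy. Tarjan showed in 1983 how to compute this hierarchy in $O(m\log n)$ time. The best known algorithms for the emptiness of parity automata and for elimination trees of unsymmetric matrices rest on the same method.

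We show that the logarithmic factor is not optimal. Given the edges in sorted order, our Las Vegas algorithm computes the hierarchy in $O(m\log^{9/10}n\,(\log\log n)^3)$ expected time, at every edge density. The bound carries over to both applications.

The main ingredient is a graph search that treats $d$ thresholds at once. Up to $\log\log n$ factors, it runs in linear time plus $\log^4 d$ for each vertex whose edges first lie on cycles at different thresholds.
\end{abstract}

\section*{Introduction}

A directed graph with weighted edges describes a whole family of graphs: for each threshold $t$, keep the edges of weight at most $t$. The strongly connected components of these graphs are nested, and together they form a tree. This tree is the directed counterpart of the single-linkage dendrogram. It is used for clustering asymmetric data~\cite{T82,T83} and for constructing preconditioners~\cite{DK13}.

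The same object appears under other names. If weights are insertion times, computing it is the offline incremental SCC problem~\cite{Deng26}. If they are priorities, it decides whether a parity automaton accepts some word~\cite{KKV01}. If they come from the order of rows in a sparse unsymmetric matrix, it gives the elimination tree~\cite{EL05,KU13}.

For undirected graphs with sorted edges, a union--find structure builds the tree in almost linear time. A single directed graph can also be decomposed in linear time~\cite{T72}. For the directed hierarchy, however, the best bound we know of is still Tarjan's $O(m\log n)$~\cite{T83}, even for sorted edges. His algorithm halves the range of weights recursively, so each scan of an edge reveals one bit of the threshold at which that edge first lies on a cycle.

\paragraph{Contribution}
We compute the hierarchy of a graph with sorted edges in expected time
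\[O\bigl(m\log^{9/10}n\,(\log\log n)^3\bigr).\]
We group the weights into $d$ colours and decompose all $d$ threshold graphs in one search, which reveals $\log d$ bits per edge. The search is expensive only where edges that close cycles at different colours meet. We show that, on average, an edge is rarely responsible for such a meeting: either its subproblem shrinks sharply, or a few forward-backward searches remove it. We do not reach linear time, and we make no claim that the exponent $9/10$ is optimal.

\subsection*{Structure of the paper}
Section~\ref{s:def} states the problem. Section~\ref{s:alg} recalls two known decomposition methods, presents the coloured search, proves it correct and counts its steps. Section~\ref{s:impl} gives the data structures. Section~\ref{s:main} combines these parts into the main result, Theorem~\ref{t:main}, and derives the applications.

\subsection*{Related Work}
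Tarjan first obtained $O(m\log^2 n)$~\cite{T82} and then $O(m\log n)$~\cite{T83}. King, Kupferman and Vardi~\cite{KKV01} test the emptiness of a parity automaton with $k$ priorities in $O(m\log k)$ time, which is $O(m\log n)$ in the worst case. Kaya and U\c{c}ar~\cite{KU13} construct unsymmetric elimination trees in $O(m\log n)$ time. Recent work on incremental SCCs with predictions~\cite{Deng26} still builds on this recursion. The online algorithms of Bernstein et al.~\cite{BPW19} for deletions and of Chen et al.~\cite{CKLMP24} for insertions also solve our problem, in time $O(m\log^4 n)$ and $m^{1+o(1)}$, respectively.

Several of our tools have predecessors. Growing a path and contracting its cycles underlies path-based SCC detection~\cite{G00} and algorithms for optimum branchings~\cite{T77}. Galil and Naamad~\cite{GN80} keep abandoned path fragments for later use. Duan et al.~\cite{DLWX18} speed up single-source bottleneck paths by a many-way split whose expensive operations are charged to edges that leave the recursion, and our outer recursion follows that principle. Splitting at a random pivot is the forward-backward method~\cite{FHP00}; Arora et al.~\cite{AEH24} use it with bottleneck searches. Two of our amortised arguments are standard for path compression~\cite{TvL84}, and a third uses a sum of logarithms of gaps, as in~\cite{FT98}.

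\section{Problem Definition}\label{s:def}

\subsection{Graphs and Strongly Connected Components}
Let $G=(V,E)$ be a directed graph with $n$ vertices, $m$ edges, no isolated vertices and a weight $w(e)$ on each edge. We allow parallel edges, which arise from contraction; without them, $\log m=O(\log n)$. A \emph{strongly connected component} is a maximal set of mutually reachable vertices. We write $G_t$ for the graph on $V$ formed by the edges of weight at most $t$.

\subsection{Hierarchical SCC Decomposition Problem}

\begin{defi}
The \emph{closing time} $\nu(e)$ of an edge $e$ is the least $t$ such that $e$ lies on a cycle of $G_t$.
\end{defi}

\begin{problem}[Hierarchical SCC decomposition]\label{p:main}
Given $G$ with its edges sorted by weight, compute $\nu(e)$ for every edge $e$.
\end{problem}

The SCCs of $G_t$ are the connected components of the undirected graph formed by the edges with $\nu(e)\le t$. Union--find therefore turns the closing times into the hierarchy. Loops have $\nu(e)=w(e)$ and edges between SCCs of $G$ have $\nu(e)=\infty$. We may thus restrict ourselves to strongly connected graphs without loops, which we call \emph{instances}. The number of edges of an instance $H$ is $|H|$.

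\section{Algorithm}\label{s:alg}

\subsection{Computation Model}\label{s:model}
We use a RAM with words of logarithmic length. Some assumption on the order of the weights is needed, since building the hierarchy includes sorting. Integer weights can be sorted within our time bound~\cite{H04}.

Besides union--find, which takes inverse-Ackermann amortised time~\cite{TvL84}, we use finger trees~\cite{HM82,TvW88,HP06}. They maintain sequences with the following amortised bounds, where $\delta$ is the distance of an element from the nearer end of its sequence.
\begin{itemize}
\item In time $O(\log(\delta+2))$ we can find the sequence and position of a given element, delete the element, or split the sequence before it. Concatenation takes time logarithmic in the shorter length.
\item If the elements have weights, the maximum is available in constant time, and the first element of weight at least $t$ is found in time $O(\log(\delta+2))$.
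\item If neither weights nor positions are maintained, insertion next to a given element takes constant time.
\end{itemize}

\subsection{Divide-and-Conquer Algorithm}\label{s:dc}
Divide the weights of an instance $H$ into consecutive groups, called \emph{colours}, and suppose we know the closing times with respect to colours. Take a colour $t$ and an SCC $S$ of the graph of colours at most $t$. The \emph{region} of $S$ is built from the edges in $S$ that close at colour $t$. We contract the SCCs of the graph of colours below $t$, delete the resulting loops, and raise all weights of lower colours to the least weight of colour $t$.

A deleted loop has colour $t$ and satisfies $\nu(e)=w(e)$. Every other edge belongs to exactly one region, and every non-empty region is an instance. The edge has the same closing time there as in $H$: at a threshold within colour $t$, the contracted sets are already strongly connected, and every cycle through the edge stays in $S$.

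With two colours, one SCC computation finds the regions. Recursion then gives Tarjan's algorithm, which takes $O(|H|\log(k+1))$ time for $k$ distinct weights.

\subsection{Forward-Backward Algorithm}\label{s:fb}
Let $\tau(u,v)$ be the least threshold at which $u$ and $v$ are strongly connected, with $\tau(u,u)=-\infty$. For a \emph{pivot} $p$, we obtain all values $\tau(p,v)$ in linear time by inserting the edges in sorted order and maintaining the vertices reachable from $p$ and those reaching $p$. Keep the edges $e=(u,v)$ with $w(e)<\tau(p,u)=\tau(p,v)$. The SCCs of the kept graph are the new instances.

Always $\nu(e)\le\max\{w(e),\tau(p,u),\tau(p,v)\}$. If the inequality is strict, then all vertices of an optimal cycle through $e$ have the same value $\tau(p,\cdot)$, and the entire cycle is kept. Hence the new instances preserve closing times, and equality holds for all other edges. In particular, all edges at $p$ are resolved.

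\begin{lem}\label{l:pivot}
Given at most $\kappa$ vertices of an instance $H$, with $\kappa\ge2$, we can in expected time $O(|H|\log\kappa)$ resolve all edges incident with them and divide the unresolved edges into disjoint instances.
\end{lem}
\begin{proof}
Choose a random given vertex as the pivot, and repeat in every new instance that contains a given vertex. If an edge with tail $u$ survives the pivot $p$, its new instance contains only vertices $q$ with $\tau(u,q)<\tau(u,p)$. In expectation, these include at most half of the given vertices. Each edge therefore takes part in $O(\log\kappa)$ expected steps.
\end{proof}

\subsection{Coloured Search Algorithm}
Until the end of Section~\ref{s:impl}, $G$ is an instance whose weights are colours in $\{1,\dots,d\}$, where $d\ge2$ is a power of two. Every vertex is incident with at most three edges. Put $s=\log^4d$, assume $n\ge s$, and let $\lambda=\log\log(n+d+16)$.

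A vertex $v$ is \emph{pure} if all its edges have the same closing time, called its \emph{value}. Otherwise it is \emph{mixed}. Let $b$ be the number of mixed vertices. The algorithm does not know which vertices are pure.

\paragraph{Cells}
We maintain a rooted tree whose leaves are the vertices. Its inner nodes are called \emph{cells}, and we identify a node with the set of vertices below it. Each node $X$ has a colour $c(X)$. Leaves have colour $0$, the root has colour $d+1$, and colours strictly increase towards the root. A cell never loses vertices. It may gain vertices, or be \emph{fused} with cells of the same colour.

An edge is \emph{settled} once its closing time has been reported. A vertex is \emph{live} while it has an unsettled outgoing edge, and one such edge is its \emph{pointer}. A cell is live if it has a live child. All other nodes are \emph{dead}.

The live children of a live cell are divided into non-empty lists. One list is the \emph{stack} and the others are \emph{loose}. The \emph{exit} $\ex(v)$ of a live vertex is its pointer. The exit of a live cell is the exit of the last node of its stack. We maintain three invariants.
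\begin{enumerate}
\item[(I1)] Each cell $K$ other than the root is strongly connected by current or former pointers that lie inside $K$ and have colour at most $c(K)$.
\item[(I2)] If $Y$ directly follows $X$ in a list of $K$, then $\ex(X)$ ends in $Y$ and has colour below $c(K)$.
\item[(I3)] If $X$ is last in a loose list of $K$, then $\ex(X)$ ends in $K\setminus X$ and has colour at most $c(K)$.
\end{enumerate}
By (I2) and (I3), the only pointer that can leave a node is its exit.

Initially all vertices are children of the root. We choose a vertex $r$ and a spanning tree directed towards $r$. Each vertex $v\ne r$ forms its own loose list and takes its tree edge as its pointer. The stack consists of $r$, which takes any outgoing edge.

The \emph{current edge} $e=(x,y)$ is the exit of the root. The \emph{current cell} $A$ is the lowest common ancestor of $x$ and $y$, and $Y$ is the child of $A$ containing $y$. Algorithm~\ref{a:search} repeats the following steps.

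\paragraph{Settling an edge}
\Settle{} applies if $w(e)\ge c(A)$ or $Y$ is dead. It reports $\nu(e)=\max\{w(e),c(A)\}$. If $x$ has another unsettled outgoing edge, any such edge becomes its pointer and is called \emph{fresh}. The first pointer of $r$ is also fresh. Otherwise $x$ dies and is removed from its stack. A cell whose stack becomes empty makes one of its loose lists the stack. If it has none, it dies and is removed in the same way.

\paragraph{Extending the stack}
If \Settle{} does not apply and $Y$ is in a loose list, \Extend{} moves the suffix of that list starting at $Y$ to the end of the stack of $A$.

\paragraph{Closing a cycle}
In the remaining case $Y$ is on the stack of $A$, and we perform \Close. Let $Z$ be the suffix of the stack starting at $Y$. The exits of its nodes, called \emph{links}, join these nodes in a cycle. Let $t<c(A)$ be the largest colour of a node or link of $Z$. There are two cases.

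\Descend{} is used if $t$ is attained by a single node $J$ and by no link. Let $\sigma$ be the largest colour among the links and the other nodes. Let $y'$ be the head of the link entering $J$, and let $x'$ be the tail of $\ex(J)$. Let $L$ be the lowest common ancestor of $x'$ and $y'$ among those of colour above $\sigma$; it is $J$ or a descendant of $J$. We append the other nodes of $Z$ to the stack of $L$, in cyclic order starting after $J$. In the stack of $A$, the node $J$ replaces $Z$.

Otherwise \Merge{} replaces $Z$ by a cell $N$ of colour $t$. The cells of colour $t$ in $Z$ are fused into $N$, which inherits their children and loose lists. The other nodes of $Z$ become children of $N$. To form the remaining lists, replace each fused cell in the cyclic sequence $Z$ by its stack. Then cut the sequence at every link that has colour $t$ or enters a fused cell. One piece becomes the stack and the others become loose.

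The stack is chosen by \emph{rank}. If no cell is fused, $N$ has rank $0$ and any piece will do. Otherwise we choose the piece containing the stack of a fused cell of maximum rank. Then $N$ takes this rank, increased by one if the maximum is attained twice.

\paragraph{Pulling a short path}
Before the other steps, a fresh edge $e=(x,y)$ is offered a shortcut. Let $K$ be the parent of $x$, and follow pointers along $y=v_1,v_2,\dots$. \Pull{} applies if, for some $1\le k\le s$,
\begin{itemize}
\item $v_{k+1}$ is a child of $K$;
\item each of $v_1,\dots,v_k$ is live, has a parent of colour above $c(K)$, and is not last in a stack;
\item $e$ and the pointers of $v_1,\dots,v_k$ have colours at most $c(K)$.
\end{itemize}
It removes $v_1,\dots,v_k$ from their lists and appends them to the stack of $K$. It then cuts this stack at every pointer of colour $c(K)$. The first piece remains the stack and the others become loose.

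\begin{algorithm}[t]
initialise the root, the pointers and the lists\;
\While{the root is live}{
  \lIf{the current edge has just become a fresh pointer and \Pull{} applies}{\Pull}
  determine $e$, $A$ and $Y$\;
  \lIf{$w(e)\ge c(A)$ or $Y$ is dead}{\Settle}
  \lElseIf{$Y$ is in a loose list}{\Extend}
  \lElse{\Close{} (by \Descend{} or \Merge)}
}
\caption{Coloured Search}\label{a:search}
\end{algorithm}

\paragraph{Example}
Take the edges $r\to u$, $u\to v$, $v\to r$ and $u\to r$, with colours $1,3,1,2$, and let $u$ initially point to $v$. Two \Extend{} steps give the stack $r,u,v$. \Merge{} creates a cell of colour $3$ with stack $v,r,u$, and $u\to v$ is settled at $3$. The fresh edge $u\to r$ then creates a cell $\{r,u\}$ of colour $2$. Both its edges are settled at $2$, and it dies. Finally $v\to r$, which now enters a dead child, is settled at $3$.

\subsection{Correctness and Complexity of the Coloured Search}

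\begin{thm}\label{t:correct}
The coloured search terminates and reports the closing time of every edge.
\end{thm}
\begin{proof}
\Settle{} and \Extend{} preserve the invariants directly. In \Close, the links supply the cycle needed for (I1), and every pointer that entered $Z$ now enters the node replacing it. In \Descend, $x'\in L$ gives $\ex(L)=\ex(J)$, and the links have colour at most $\sigma<c(L)$, so (I2) holds. In \Merge, the cuts ensure (I2) and (I3).

For \Pull, remove the vertices in the order $v_k,\dots,v_1$. Since $v_i$ is not last in a stack, its parent contains $v_{i+1}$, which by now is in $K$. This parent is therefore an ancestor of $K$. If $v_i$ has a successor in its list, that successor contains $K$ and hence $x$. So $v_i$ is last in a loose list or second to last in a stack, and moving it into $K$ preserves the invariants.

Now consider a \Settle{} step. By (I1), or by strong connectivity of $G$ if $A$ is the root, $w(e)\le\nu(e)\le\max\{w(e),c(A)\}$. It remains to show $\nu(e)\ge c(A)$ when $Y$ is dead. Every edge leaving $Y$ was settled in a cell that is now, up to fusion, a proper ancestor of $Y$. By induction, its closing time is at least $c(A)$. Every cycle through $e$ uses such an edge. So the report is correct; in particular, no edge is settled in the root.

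Between two \Settle{} steps, each \Close{} lowers the colour of the current cell, and each \Extend{} removes nodes from its loose lists. Hence the search terminates, and it does so only when all edges are settled.
\end{proof}

A \emph{round} is a maximal sequence of steps whose only \Settle{} is its last step. The \emph{colour of the round} is the colour of the current cell at that step. The \emph{level} of a pointer is the colour of the lowest common ancestor of its ends. By convention, a fresh edge has level $\infty$ at the start of its round. Levels never increase.

\begin{lem}\label{l:round}
In a round of colour $W$, let $C$ be the set of links of the last \Close. If there is no \Close, let $C$ consist of the fresh edge and the pulled pointers, if any.
\begin{enumerate}
\item[(a)] The round sets the levels in $C$ to $W$ and changes no other level.
\item[(b)] Suppose the round contains a \Pull{} or \Close. Then $C$ contains the fresh edge and all links of the round, and $\nu\le W$ on $C$. Moreover, $C$ has a cyclic order in which the head of each edge and the tail of the next lay, at the start of the round, in a common node of colour at most $W$.
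\item[(c)] A \Merge{} with a link of colour $t$ is the last \Close{} of its round.
\end{enumerate}
\end{lem}
\begin{proof}
For a cell $K$, let $D(K)$ be the graph on its live children with an arc $X\to X'$ whenever $\ex(X)$ ends in $X'\ne X$ and has colour below $c(K)$. Out-degrees are at most one. We claim that every cycle of every $D(K)$ uses the current edge.

This holds initially. \Extend{} only advances the current edge along arcs. At a \Settle, the current edge is not an arc, so there is no cycle, and only a fresh edge can create one. \Close{} collapses the cycle of $D(A)$ into a sink. In the receiving cell, $L$ or $N$, a cycle must use a link. It then uses all links, since each former cell could be left only by its exit. The new current edge is one of them. The same argument applies to \Pull, with the fresh edge and the pulled pointers in place of links. This proves the claim.

Consequently, the first \Close{} of a round has the fresh edge and the pulled pointers among its links, and each later \Close{} has all earlier links among its own. A link of colour $t$ is not an arc of $D(N)$, which gives (c).

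The cycle of the last \Close{} or \Pull{} gives (b). For a \Descend, use $L$ in place of $J$. The nodes involved were not modified earlier in the round, since only the current cell and its ancestors were. For (a), observe that a moved node stays inside its former parent, and that only its exit leaves it. Thus only links, pulled pointers and the fresh edge change level.
\end{proof}

We need three facts about a pure vertex $v$ of value $W$.
\begin{enumerate}
\item[(P1)] Its parent has colour at least $W$. This follows from (I1).
\item[(P2)] Once an edge leaving $v$ is settled, its parent has colour exactly $W$.
\item[(P3)] If $v\ne r$, its parent always contains its successor in the initial spanning tree.
\end{enumerate}
For (P3), whenever a vertex moves to a parent of lower colour, that parent contains the head of its pointer. By (P1) and (P2), $v$ makes no such move after its first pointer is settled.

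A round is \emph{hard} if it starts with a fresh edge $(x,y)$, the vertices $x$ and $y$ have different parents, and \Pull{} does not apply. A round is \emph{special} if it is the first round, if it is hard, if its fresh or settled edge has a mixed end, or if it pulls a mixed vertex. Let $h$ be the number of special rounds plus $b$.

\begin{lem}\label{l:special}
We have $h=O(b+n/s)$. Only special rounds contain a \Close, and there are at most $2h$ \Merge{} steps.
\end{lem}
\begin{proof}
There are $O(b)$ edges with a mixed end. Suppose a \Pull{} with pure $x$ moves a mixed vertex. The first such vertex has an edge of closing time $c(K)$ and receives a parent of colour $c(K)$. This happens at most three times per vertex. It remains to count hard rounds with pure $x$ and $y$.

Choose a residue class modulo $s$ that contains the depths of at most $n/s$ vertices of the spanning tree. The \emph{anchors} are these vertices, $r$, and the vertices whose tree successor is mixed. There are $O(b+n/s)$ of them. For pure $v$, let $a(v)$ be the first anchor on the tree path from $v$. The path up to $a(v)$ has at most $s$ vertices, all pure and of the same value. By (P1) and (P3), a cell with this colour that contains $v$ also contains $a(v)$.

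Let $x$ and $y$ have value $W$. By (P2), the parent $K$ of $x$ has colour $W$, so $a(x)\in K$. We claim that $a(y)\notin K$ in a hard round. Otherwise, consider the first vertex in $K$ on the tree path from $y$. It is a child of $K$ by (P1). The earlier vertices have parents of colour above $W$, since a parent of colour $W$ would contain $a(y)$ and equal $K$. So they still have their initial pointers, which stay inside their parents. None is last in a stack, because the exit of a cell not containing $x$ leaves that cell. Thus $y$ is a child of $K$ or \Pull{} applies, a contradiction.

When another fresh edge next starts inside $K$, or inside a cell fused from $K$, the edge $(x,y)$ is either settled or no longer leaves the cell. In both cases the cell contains $y$, and hence $a(y)$. So different hard rounds of value $W$ see different non-empty sets of anchors of value $W$ in $K$. These sets form a laminar family, whose size is at most twice the number of such anchors. Summing over $W$ bounds $h$.

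In a round that is not special, a first \Close{} would take place in $K$ and have $(x,y)$ as a link. This would give $\nu(x,y)<c(K)$, contrary to (P2). Finally, at most $h$ \Merge{} steps have a link of colour $t$, by Lemma~\ref{l:round}(c). Every other \Merge{} reduces the number of cells.
\end{proof}

To count \Descend{} steps, we examine the colours at all scales. Fix a dyadic interval $I=(\theta,\theta']\subseteq(0,d]$. A \emph{block} is a maximal node of colour at most $\theta$. A pointer is \emph{relevant} if its level is in $I$ and its closing time is at most $\theta$. A block is \emph{regular} if no relevant pointer enters it, or if exactly one does and a pointer of the same level leaves the block. In the analysis we mark some vertices; a block is marked if it contains one.

\begin{lem}\label{l:marks}
Vertices can be marked during the search so that, at the start of every round, all unmarked blocks are regular. Every mixed vertex having an edge with closing time in $I$ is marked from the outset. The number of marks, summed over all dyadic intervals of any one length, is $O(h)$.
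\end{lem}
\begin{proof}
Besides the initial marks, we mark the following after each special round of colour $W\in I$:
\begin{itemize}
\item the tail of the settled edge and the head of the fresh edge;
\item the head of every other edge of $C$ whose old level exceeded $\theta'$, provided that this head lay in a cell with colour in $I$ at the start of the round.
\end{itemize}
Heads of the second kind lie in distinct maximal cells with colour in $I$, and the round unites these cells. The number of such maximal cells increases only when a \Merge{} without fusion creates one, which happens at most once per special round of colour in $I$. This gives the bound on the number of marks.

Initially no pointer is relevant. Consider a round of colour $W$.

\emph{Case $W>\theta'$.} Neither the blocks nor the pointers with level in $I$ change.

\emph{Case $W\le\theta$.} Either the round takes place inside one block and affects no regularity, or $C$ traverses a cycle of blocks, which are united. Suppose all these blocks are unmarked and a relevant pointer enters one of them. The pointer leaving that block belongs to $C$ and has the same level, so it is relevant too. Continuing around the cycle, we find that the fresh edge has level in $I$, which is false. Hence an unmarked union is regular.

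\emph{Case $W\in I$, round not special.} The blocks do not change. The tails of the edges of $C$ and of the settled edge are pure, with values above $\theta$. These edges are not relevant, and their tails are singleton blocks that no relevant pointer enters.

\emph{Case $W\in I$, round special.} Again the blocks do not change. Without a \Pull{} or \Close, the first two marks suffice. Otherwise we use the cyclic order of Lemma~\ref{l:round}(b). Let $Q$ be a block that remains unmarked. If $Q$ lay in no cell with colour in $I$, no relevant pointer entered it. Now at most one edge of $C$ enters it, and then the next edge leaves it with the same level $W$.

If $Q$ did lie in such a cell, every edge of $C$ entering $Q$ already had its level in $I$. So the relevant pointers entering $Q$ are unchanged. Suppose there is one, $g$, and let $g'$ be the pointer leaving $Q$. Both had the same level $a$. If $a\le W$, neither level changes, so assume $a>W$.

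No edge with closing time in $I$ ends in $Q$, as its head would be mixed and marked. It follows that no node of colour at most $W$ properly contained $Q$. Indeed, (I1) would give a current or former pointer from that node into $Q$. Its closing time would be at most $W$, hence at most $\theta$. It could not have been settled at a level above $\theta$, so it would be a second relevant pointer.

Therefore, if $g\in C$, the next edge of $C$ leaves $Q$ and is $g'$. If $g'\in C$, the preceding edge of $C$ enters $Q$, is relevant, and is $g$. The two levels remain equal, and $Q$ remains regular.
\end{proof}

\begin{thm}\label{t:steps}
The search performs $O(h\log^2d)$ \Close{} steps and $O((n+h\log^2d)\lambda)$ \Extend{} steps.
\end{thm}
\begin{proof}
Call a \Descend{} a \emph{pass} if $x'$ and $y'$ lie in the same child of $L$, and a \emph{detour} otherwise.

\emph{Detours.} Consider a round of colour $W$. If a detour is followed by another \Close, then $C$ contains the exit of the child of $L$ containing $y'$. Its old level is $c(L)\in(W,d]$, and different detours give different levels. Divide $(W,d]$ into at most $\log d$ dyadic intervals, and suppose one of them, $I$, contains $p$ of these levels.

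For each such level $a$, follow $C$ from an edge of level $a$. The level stays $a$ across regular blocks, and the fresh edge has level $\infty$. We therefore reach a marked block by an edge of level $a$. Since $C$ enters each block at most once, the round unites at least $p$ marked blocks. For fixed $I$, the sum of $p-1$ over all rounds with $p\ge1$ is thus at most the number of marks. By Lemma~\ref{l:marks}, there are $O(h\log d)$ detours.

\emph{Passes.} The \emph{gap} of a cell is the colour of its parent minus its own. Gaps never increase, and the sum of their logarithms receives $O(h\log d)$ in total from new cells. A pass is immediately followed by a \Close{} in $L$ with maximum colour $\sigma$. If that step is a \Descend, its node $J^*$ is one of those just moved.

Let $g=c(A)-c(J)$ and $g^*=c(L)-c(J^*)$. The pass lowers the gap of $J^*$ from at least $g+g^*$ to $g^*$. The sum of logarithms drops by at least
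\[\log\frac{g+g^*}{g^*}\ \ge\ 1+\tfrac12(\log g-\log g^*).\]
Over $p$ consecutive passes this telescopes to at least $p-O(\log d)$. Each maximal run of passes ends at a detour or a \Merge. Hence there are $O(h\log^2d)$ passes.

\emph{Extensions.} Each edge causes at most one cut by its colour, so $O(n+h)$ loose lists are created. For a loose list $\Lambda$, let $p(\Lambda)$ be the rank of its cell when $\Lambda$ became loose. Let $q(\Lambda)$ be the rank of its cell when \Extend{} last shortened it. At that moment the last exit of $\Lambda$ led into the stack. Nodes return from a stack to a loose list only when the rank of their cell increases. So if this exit now leads into a loose list $\Lambda'$, then $p(\Lambda')>q(\Lambda)$.

Consider consecutive \Extend{} steps in a cell of rank $R=O(\log n)$. Charge the first and last use of a list to that list. Any other use raises $q(\Lambda)-p(\Lambda)+1$ to $R-p(\Lambda)+1$. If this quantity at least doubles, charge the list; this happens $O(\lambda)$ times. Otherwise $R-p+1$ is at least halved on passing to the next list. Thus $O(\lambda)$ steps remain uncharged per run and per first use of a list. There are $O(n+h\log^2d)$ runs.
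\end{proof}

\section{Implementation}\label{s:impl}
Put $M=n+bs$, so that $h\log^4d=O(M)$. By Theorem~\ref{t:steps}, we can spend $O(\log^2d)$ time on a \Close. The other steps must be much cheaper. All union--find overheads below fit within the final bound $O(M\lambda^2)$, and we omit them.

\subsection{Lists and Chunks}
Each list is divided into \emph{chunks} of at most $d^2$ consecutive nodes. A chunk is a finger tree and records its cell; fusions are tracked by union--find. Each node stores the pointer from its predecessor, and its weight is the larger of the colour of this pointer and its own colour. A list is an unweighted finger tree of chunks. Dead nodes record their parents directly. We can thus find the parent of any node in $O(\log d)$ time, and faster near an end of its chunk.

Initial and pulled vertices form singleton chunks. Whenever we locate the live child $Y$ entered by the current edge or by the last pulled pointer, we split its chunk before $Y$.

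\Close{} scans the chunks of $Z$ and isolates the nodes and links of colour $t$ by splitting. Within each resulting piece, it greedily concatenates the chunks of moved nodes, as long as their size stays at most $d^2$. A node moves to a lower colour at most $d$ times. So, apart from the first chunk of each piece, this produces $O((n+h)/d)$ chunks overall.

Call $(Y,W)$ a \emph{seam} if $Y$ is located in a cell of colour $W$ while it has a predecessor in its list. The seam \emph{sinks} if $Y$ is later fused or moved to a lower colour.

\begin{lem}\label{l:seams}
There are $O(h\log^2d)$ seams $(Y,W)$ for which $Y$ is not a pure vertex of value $W$. They include all seams that sink.
\end{lem}
\begin{proof}
The second statement is (P1). Let $e$ be the pointer by which $Y$ was located. Set aside the seams made in special rounds at which $e$ is fresh, pulled or already a link, or which are directly followed by a \Close. There are $O(h\log^2d)$ of these. For all others, $\nu(e)\le W$.

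If the seam does not sink, $Y$ dies as a child of a cell of colour $W$, so $\nu(e)=W$. The same equality holds if $e$ is fresh or pulled in a round that is not special. In both cases the head of $e$ is mixed, and there are $O(b)$ such seams.

For a remaining seam, $Y$ is in a loose list. Both $e$ and the pointer from the predecessor of $Y$ had level $W$ at the start of the round. Take $I=(W-1,W]$. Either both pointers are relevant, or one has closing time $W$ and a mixed head. In either case $Y$ is a marked block. A \Close{} that sinks $j$ marked blocks unites them, and \Pull{} sinks only vertices, each once per colour. These seams therefore number at most twice the marks plus the number of \Close{} steps.
\end{proof}

\subsection{Ancestor Queries}
Let $\anc(v,t)$ be the highest ancestor of $v$ with colour at most $t$, possibly $v$ itself.

\begin{lem}\label{l:anc}
Any $k$ ancestor queries take $O((k+h)\log^2d)$ time.
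\end{lem}
\begin{proof}
For a cell $K$ and $j\le\log d$, let $c_j(K)$ be $c(K)$ rounded up to a multiple of $2^j$. We keep a shortcut, initially absent, from $K$ to an ancestor of colour at most $c_j(K)$. Ancestors remain ancestors, so shortcuts stay valid. To find $\anc(K,c_j(K))$, follow these shortcuts, using parents where they are absent, and redirect all visited cells to the result.

Each redirection either doubles the colour difference spanned by the shortcut, or the step halved the remaining difference. A search thus costs $O(\log d)$, plus $O(\log d)$ in total for each pair $(K,j)$.

For a general query, move to the parent $K$ if its colour is at most $t$, and jump to $\anc(K,c_j(K))$ for the largest $j$ with $c_j(K)\le t$. On repetition, $j$ strictly decreases. So there are $O(\log d)$ searches.
\end{proof}

A lowest common ancestor is found by binary search with $O(\log d)$ queries. We need it only at the start of a hard round and in a detour. A pass is recognised by $\anc(x',\sigma)=\anc(y',\sigma)$, and then $L$ is the parent of this node. At all other times the current cell is known from the preceding step or is the parent of $x$. This uses $O(h\log^2d)$ queries.

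\subsection{Finding the Entered Child}
We do not need $Y$ if $w(e)\ge c(A)$, or if $e$ leads to a node just removed from the stack. After a \Close{} and at the start of a hard round, we use $Y=\anc(y,c(A)-1)$. For other fresh or pulled pointers, a parent lookup suffices. In the remaining case, $e$ was the last exit of a loose list. This case is too frequent for ancestor queries, so we use hints.

When \Extend{} leaves a non-empty prefix before $Y$, that list receives a \emph{handle} for the pair $(Y,c(A))$. Handles are kept in a union--find structure, and each set has a representative node. The representative lies in the same child of the cell as the head of the last exit of the list. This remains true when \Pull{} shortens the list, since the pulled vertex joins that child.

If the representative is still a child, it is $Y$. It is then dead or first in its chunk, so the test takes constant time. Otherwise the hint \emph{fails}. We find $Y$ by an ancestor query, unite the set with that of $(Y,c(A))$, and make $Y$ the representative.

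Each failure retires a representative handle for good. Such a handle came from a sinking seam or was created at an earlier failure. A failure at a vertex creates at most one handle, and these failures are counted by sinking seams. After a failure at a cell, $Y$ is the node left by a \Close{} in $A$, so these failures create at most one handle per \Close. Hence there are $O(h\log^2d)$ failures.

A list without a handle is used at most once in that state. We look up the parent of $y$, and make an ancestor query if $y$ is not a child of $A$. For the initial lists, this happens only just before a \Close. \Merge{} creates $O(h)$ lists whose last exit has colour below that of the cell. For a list created by \Pull, it happens only if that round was special or $y$ is mixed. In total, we again make $O(h\log^2d)$ queries.

\subsection{Running Time}

\begin{thm}\label{t:search}
The coloured search runs in deterministic time $O((n+b\log^4d)\lambda^2)$.
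\end{thm}
\begin{proof}
Ancestor queries take $O(h\log^4d)=O(M)$ time.

\emph{Pulls.} In a successful \Pull, each moved vertex is among the last $s+1$ nodes of its chunk, so it costs $O(\log s)=O(\lambda)$. We abandon an attempt as soon as a lookup finds a vertex that is neither a child of $K$ nor so placed. A special round therefore spends $O(s\lambda)$ time. In other rounds, each moved vertex is pure and reaches its final colour. The total is $O(M\lambda)$, apart from the final lookup, whose cost is that of the ensuing split.

\emph{Splits.} Consider splits made in, or on entering, a cell of colour $W$. Those at nodes other than pure vertices of value $W$ come from Lemma~\ref{l:seams}, from links of colour $W$ with a mixed head, or from $O(1)$ positions per \Close{} or fused cell. They cost $O(h\log^3d)$ over all $W$.

For the others, consider a maximal run of $\rho$ pure vertices of value $W$ in a chunk. If another node precedes the run, the first split costs $O(\log d)$. We charge it to the pointer entering the run, which has closing time $W$ and a mixed tail. In every other split, one of the two parts lies within the run. These splits cost $O(\rho)$ together: separating a part from the rest costs at most its length, and splitting a sequence repeatedly at a cost logarithmic in the smaller part takes linear time. Each pure vertex is in such a run at most twice, before and after concatenation. The total is $O(n+b\log d)$.

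\emph{Concatenations.} Appending a singleton takes constant time. Any other appended chunk starts at a sinking seam, at one of $O(1)$ positions per \Close{} or fused cell, after a cut at a link whose head is mixed, or at one of the $O((n+h)/d)$ boundaries forced by the size limit. At $O(\log d)$ each, the total is $O(M)$.

\emph{Lists of chunks.} Count a chunk as new whenever it is split or takes part in a \Close. Then $O(M\lambda)$ chunks are created, which pays for the scans in \Close. An \Extend{} that moves $j$ chunks costs $O(1+\log j)$. Between two such moves of a chunk, the rank of its cell increases. So the numbers $j$ sum to $O(M\lambda\log n)$, over $O(M\lambda)$ steps. By concavity of the logarithm, these steps take $O(M\lambda^2)$ time.

Removing dead nodes and replacing empty stacks take constant amortised time each.
\end{proof}

\section{Decomposition with Arbitrary Weights}\label{s:main}

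\subsection{The Complete Algorithm}
Let $m$ again be the size of the original input, which we may assume is large. Fix
\[\log d=\lceil\log^{1/10}m\rceil,\qquad s=\log^4d,\qquad \log\kappa=\lceil\log^{1/2}m\rceil,\qquad \lambda=\log\log m .\]
A region of an instance $H$ is \emph{large} if it has more than $|H|/\kappa$ edges, and \emph{small} otherwise. A \emph{hub} of a large region is one of its contracted vertices that contains another large region. Each region has fewer than $\kappa$ hubs. An edge of a large region is \emph{exposed} if it is incident with a hub.

To meet the degree bound, we replace each vertex of $H$ by two balanced binary trees. One collects its incoming edges and the other distributes its outgoing edges, with one leaf per edge. An edge joins the root of the first to the root of the second. All new edges have colour $1$. The resulting graph $H'$ has $O(|H|)$ edges and preserves closing times.

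\begin{algorithm}[t]
\SetKwProg{Fn}{Function}{}{}
\Fn{\upshape\textsc{Decompose}$(H)$}{
  \lIf{$|H|\le\kappa$ or all weights are equal}{run Tarjan's algorithm and return}
  divide the $k$ distinct weights into at most $d$ colours of at most $\lceil k/d\rceil$ weights each\;
  run the coloured search on $H'$, build the regions, and resolve the loops\;
  \ForEach{non-empty region $R$}{
    \eIf{$R$ is large and has at least $|R|/s$ exposed edges}{
      apply Lemma~\ref{l:pivot} to the hubs of $R$ and \textsc{Decompose} each resulting instance\;
    }{
      \textsc{Decompose}$(R)$\;
    }
  }
}
\caption{Hierarchical SCC Decomposition}\label{a:main}
\end{algorithm}

\begin{lem}\label{l:mixed}
Let $q$ edges of $H$ become loops, belong to small regions, or be exposed. Then $H'$ has $O(q\log s+|H|/s)$ mixed vertices.
\end{lem}
\begin{proof}
Call the other edges ordinary. Two ordinary edges at the same vertex close at the same colour, since otherwise the later one would be exposed. The closing time of a tree edge is the minimum over the original edges attached below it. The edge joining two roots has the minimum of either tree. A tree node is therefore pure unless a non-ordinary edge is attached below it. Each such edge accounts for $O(\log s)$ nodes of height at most $\log s$, and there are $O(|H|/s)$ higher nodes in all.
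\end{proof}

\begin{thm}\label{t:main}
Algorithm~\ref{a:main} always solves Problem~\ref{p:main} correctly, and it runs in expected time
\[O\bigl(m\log^{9/10}m\,(\log\log m)^3\bigr).\]
\end{thm}
\begin{proof}
Correctness follows from Sections~\ref{s:dc} and~\ref{s:fb} and Theorem~\ref{t:correct}. Regions and hubs are found by union--find, in increasing order of colour. Distributing the edges in their sorted order keeps all instances sorted. By Theorem~\ref{t:search} and Lemma~\ref{l:mixed}, one call therefore costs
\[O\bigl(\lambda^3(|H|+sq)\bigr),\]
excluding pivots and recursion. We charge these costs to edges.

The number of distinct weights falls by a factor of $d$ per level, up to rounding. So an edge takes part in $O(\log m/\log d)$ calls. It belongs to a small region at most $\log m/\log\kappa$ times, since its instance then shrinks by a factor of $\kappa$. It becomes a loop at most once.

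If a large region $R$ has fewer than $|R|/s$ exposed edges, they contribute less than $|R|$ to $sq$. Otherwise all of them are resolved, in expected time $O(|R|\log\kappa)$. This is $O(s\log\kappa)$ per exposed edge, and each edge pays it at most once. The base case costs $O(\log\kappa)$ per edge.

The expected cost per edge is thus
\[O\Bigl(\lambda^3\Bigl(\frac{\log m}{\log d}+\frac{s\log m}{\log\kappa}+s\Bigr)+s\log\kappa\Bigr).\]
Since $s=\Theta(\log^{2/5}m)$, this is $O(\lambda^3\log^{9/10}m)$.
\end{proof}

\subsection{Parity Automata and Elimination Trees}

\begin{cor}
The following can be done in expected time $O(n+m\log^{9/10}n\,(\log\log n)^3)$:
\begin{enumerate}
\item[(a)] deciding the emptiness of a nondeterministic parity word automaton with $n$ states, $m$ transitions and state priorities bounded by $n^{O(1)}$;
\item[(b)] computing the elimination tree of an irreducible $n\times n$ matrix with $m$ non-zero entries.
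\end{enumerate}
\end{cor}
\begin{proof}
In both cases radix sort removes parallel edges and orders the weights in linear time.

For (a), keep the reachable states and give each transition the priority of its source. The automaton accepts some word exactly when some cycle has an even maximum weight. This holds exactly when $\nu(e)=w(e)$ for some edge of even weight.

For (b), the parent of $i$ is the least $j>i$ such that $i$ and $j$ are strongly connected in the graph of the leading $j\times j$ submatrix~\cite{EL05}. Give the edge $(i,j)$ the weight $\max\{i,j\}$. Only the component containing $j$ can be new at threshold $j$. The children of $j$ are the largest vertices of the earlier components that it absorbs.
\end{proof}

\section{Conclusions}
We have shown that the SCCs of all threshold subgraphs of a directed graph with sorted edges can be computed in $o(m\log n)$ expected time. This improves the worst-case bounds for hierarchical clustering by strong components, parity emptiness and unsymmetric elimination trees.

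Randomness is used only to choose pivots in Lemma~\ref{l:pivot}, so a deterministic version of that lemma would make the whole algorithm deterministic. Whether the problem can be solved in linear or inverse-Ackermann time, as in the undirected case, remains open.

\end{document}
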